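\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Extended states in the Anderson model]{Ergodicity and multiplicity of extended states in the Anderson model}
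\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Anderson model on $\ZZ^d$ has no eigenvalues in a set of energies if and only if, on that set, its only covariant conserved quantities are the functions of the Hamiltonian. It follows that eigenvectors in large boxes with such energies are quantum ergodic for local observables. We also prove that the absolutely continuous spectrum always has infinite multiplicity. There is no restriction on the dimension or on the strength of the disorder.
\end{abstract}

\maketitle

\section{Introduction}

This paper answers two questions about extended states of the Anderson model on $\ZZ^d$. They have become concrete with the preprint \cite{OAI}, which obtains an interval of purely absolutely continuous spectrum for $d\ge3$ and weak disorder.

The first question is whether extended states are ergodic. In a crystal the quasi-momentum is conserved. In a disordered metal only the energy should be, and a single eigenvector of a large sample should reproduce the microcanonical averages \cite{Ber,Deu,Sre}. Anantharaman and Sabri deduced quantum ergodicity from absolutely continuous spectrum for expander graphs converging to trees \cite{AS1}, including the weakly disordered Anderson model on regular graphs \cite{AS2}. Boxes in $\ZZ^d$ are neither expanders nor locally trees. On lattices, quantum ergodicity is known for classes of periodic operators \cite{MS} and for block versions of the Anderson model \cite{YY}; see \cite{Fu} for recent work on the latter. We know of no such result for the Anderson model itself, at fixed disorder and in the limit of infinite volume.

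We show that the absence of eigenvalues suffices. Suppose that $H$ has no eigenvalues in $I$, let $B$ be a covariant observable, and let $\av B(E)$ be its microcanonical average. Then
\begin{equation}\label{intro1}
\lim_{T\to\infty}\frac1T\int_0^T e^{itH}Be^{-itH}\chi_I(H)\,dt=\av B(H)\chi_I(H).
\end{equation}
Conversely, \eqref{intro1} for all $B$ excludes eigenvalues in $I$. For local $B$, the eigenvectors $\psi_j$ and eigenvalues $E_j$ in a box $\Lambda$ satisfy
\begin{equation}\label{intro2}
\lim_{\Lambda\uparrow\ZZ^d}\frac1{|\Lambda|}\,\EE\sum_{j:\,E_j\in I}
\bigl|\langle\psi_j,B\psi_j\rangle-\av B(E_j)\bigr|^2=0 .
\end{equation}
We also allow $B$ to be modulated in space. We do not prove equidistribution on the scale of the whole box; see Remark~\ref{remlimit}.

The second question concerns multiplicity. The pure point part of the spectrum is simple \cite{Si}, and so is the whole singular part \cite{JL2}. The absolutely continuous part is expected to have infinite multiplicity. This expectation is recorded in \cite{BST}, where multiplicity criteria for finite hopping operators are developed. We prove it.

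The starting point is an idea of Klein and M\"uller \cite{KM}. They isolate the zero-frequency part of the conductivity by projecting the velocity onto the kernel of the Liouvillian and resolving the result in energy. The Wegner estimate makes the resulting measure absolutely continuous, so it can be recovered at almost every Fermi energy from an approximate identity. We apply this scheme to all observables, and keep track of the dependence on the potential. This determines the kernel itself. The additional steps are a comparison of incoming and outgoing waves at one site (Lemma~\ref{lemcyclic}) and a lower bound on the overlap of resolvent vectors under resampling (Lemma~\ref{lemoverlap}). Our handling of singular spectrum in Lemma~\ref{lemcyclic} follows \cite{Si}. Zero-one laws were used for spectral questions in \cite{JL1,AW}. The passage from \eqref{intro1} to \eqref{intro2} is the usual one in quantum ergodicity \cite{Ze}.

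\section{Definitions and Results}

Let $(\omega_x)_{x\in\ZZ^d}$ be independent random variables with a common bounded density $\rho$ of compact support. We write $(\Omega,\PP)$ for the product probability space and $\EE$ for its expectation. The Anderson Hamiltonian on $\ell^2(\ZZ^d)$ is
\begin{equation}
(H_\omega\varphi)(x):=-\sum_{|y-x|=1}\varphi(y)+\omega_x\varphi(x).
\end{equation}
We usually drop $\omega$ from the notation, and set $G(z):=(H-z)^{-1}$ and $G(x,y;z):=\langle\delta_x,G(z)\delta_y\rangle$. Fix a compact interval $J\supset[-2d,2d]+\supp\rho$. It contains the spectrum of $H$ and of its restrictions to boxes.

Let $\cK_\infty$ be the algebra of essentially bounded, measurable, covariant operators, with norm $\|\cdot\|$. The trace per unit volume and the associated norm are
\begin{equation}
\cT(B):=\EE\langle\delta_0,B\delta_0\rangle,\qquad
\tn B^2:=\cT(B^*B)=\EE\|B\delta_0\|^2 .
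\end{equation}
The completion of $\cK_\infty$ in this norm is the Hilbert space $\cK_2$. We call $B\in\cK_\infty$ \emph{local} if it has finite range and $B\delta_0$ depends on finitely many $\omega_x$. Appendix~\ref{appcov} collects the facts about these spaces that we use.

Let $X$ be the position operator. For $k\in\TT^d:=(\RR/2\pi\ZZ)^d$, the operator $H_k:=e^{-ik\cdot X}He^{ik\cdot X}$ is covariant. The \emph{Liouvillian at wave vector $k$}, and the projection onto its kernel, are
\begin{equation}
\cL_kB:=H_kB-BH,\qquad \cQ_k:=\chi_{\{0\}}(\cL_k).
\end{equation}
The operator $\cL_k$ is self-adjoint on $\cK_2$, with $\|\cL_k\|\le|J|$, and
\begin{equation}\label{comm}
[H,e^{ik\cdot X}B]=e^{ik\cdot X}\cL_kB .
\end{equation}
Thus $e^{ik\cdot X}\cQ_kB$ is the time average of the observable $e^{ik\cdot X}B$. The projection studied in \cite{KM} is $\cQ_0$.

The density of states measure $\cN(S):=\cT(\chi_S(H))$ has a density $n\le\|\rho\|_\infty$. For $B\in\cK_\infty$ we have $|\cT(B\chi_S(H))|\le\|B\|\,\cN(S)$, which justifies the next definition.

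\begin{definition}
The \emph{microcanonical average} of $B\in\cK_\infty$ is a nonrandom Borel function $\av B$ on $\RR$, bounded by $\|B\|$, such that
\begin{equation}
\cT(B\chi_S(H))=\int_S\av B(E)\,\cN(dE)\quad\text{for all Borel sets }S\subset\RR .
\end{equation}
\end{definition}

Any version of $\av B$ may be used below. All proofs are given in Section~\ref{secproofs}.

\begin{theorem}\label{thmkernel}
Let $I\subset\RR$ be a Borel set.
\begin{enumerate}
\item[(i)] The following statements are equivalent.
\begin{enumerate}
\item[(a)] Almost surely, $H$ has no eigenvalues in $I$.
\item[(b)] $(\cQ_0B)\chi_I(H)=\av B(H)\chi_I(H)$ for all $B\in\cK_\infty$.
\end{enumerate}
\item[(ii)] If they hold, then $(\cQ_kB)\chi_I(H)=0$ for all $B\in\cK_\infty$ and all $k\ne0$.
\end{enumerate}
\end{theorem}

\begin{remark}
(i) By the mean ergodic theorem, (b) is \eqref{intro1} with convergence in $\cK_2$. Equivalently, every $A\in\cK_\infty$ that commutes with $H$ agrees on the range of $\chi_I(H)$ with a nonrandom function of $H$. Singular continuous spectrum in $I$ is allowed.

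(ii) Under (a), time correlations factorize at fixed energy: for $B,B'\in\cK_\infty$,
\begin{equation}
\lim_{T\to\infty}\frac1T\int_0^T\cT\bigl(B'e^{itH}Be^{-itH}\chi_I(H)\bigr)\,dt
=\int_I\av{B'}\av B\,d\cN .
\end{equation}
Part (ii) of the theorem says that density waves die out in time average.

(iii) Without disorder (b) is false, since every function of the momentum is conserved.
\end{remark}

We turn to finite volume. Let $\Lambda=\Lambda_L:=[-L,L]^d\cap\ZZ^d$ and $H_\Lambda:=\chi_\Lambda H\chi_\Lambda$ on $\ell^2(\Lambda)$. Let $(\psi_j)$ be a measurable orthonormal eigenbasis of $H_\Lambda$, extended by zero to $\ZZ^d$, with eigenvalues $E_j$. Functions $\alpha$ on $\ZZ^d$ act by multiplication, and $\alpha_y:=\alpha(\cdot+y)$.

\begin{theorem}\label{thmQE}
Suppose that $H$ almost surely has no eigenvalues in the Borel set $I$. For every local $B$ and every $y\in\ZZ^d$,
\begin{equation}\label{QE}
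\lim_{L\to\infty}\ \sup_{\alpha}\ \frac1{|\Lambda|}\,\EE\sum_{j:\,E_j\in I}
\Bigl|\langle\psi_j,\alpha_yB\psi_j\rangle-\av B(E_j)\langle\psi_j,\alpha\psi_j\rangle\Bigr|^2=0,
\end{equation}
where the supremum is over all nonrandom $\alpha:\ZZ^d\to\mathbb C$ with $|\alpha|\le1$.
\end{theorem}

\begin{remark}\label{remlimit}
(i) The choice $\alpha=1$ gives \eqref{intro2}. If $B$ is a translation, it shows that the momentum distribution of a typical eigenvector depends asymptotically only on its energy. If $B$ is a function of the potential, it shows the same for the distribution of $\omega_x$ under the weights $|\psi_j(x)|^2$.

(ii) Take $B=1$ and average \eqref{QE} over $y$ in a large cube. For periodic or almost periodic $\alpha$, we find that $\sum_x\alpha(x)|\psi_j(x)|^2$ is close to the mean of $\alpha$ for most $E_j\in I$.

(iii) The theorem does not determine $\langle\psi_j,\alpha\psi_j\rangle$ when $\alpha$ varies on the scale $L$, for instance when it is the indicator function of half of $\Lambda$. That problem remains open, and so does the rate of convergence in \eqref{QE}.
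\end{remark}

For the last theorem, let $P_{\mathrm{ac}}$ be the projection onto the absolutely continuous subspace of $H$.

\begin{theorem}\label{thmmult}
\begin{enumerate}
\item[(i)] For Lebesgue-a.e.\ $E$, we have $G(x,0;E+i0)\to0$ in probability as $|x|\to\infty$.
\item[(ii)] There is a nonrandom Borel set $\mathfrak A\subset\RR$ such that, almost surely, the absolutely continuous part of $H$ is unitarily equivalent to multiplication by $E$ on $L^2(\mathfrak A,dE;\ell^2(\mathbb N))$.
\item[(iii)] For every $C<\infty$,
\begin{equation}\label{escape}
\lim_{T\to\infty}\frac1T\int_0^T\EE\bigl\|\chi_{\{|x|\le CT^{1/d}\}}\,e^{-itH}P_{\mathrm{ac}}\delta_0\bigr\|^2\,dt=0 .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
(i) The proof of Theorem~\ref{thmmult} applies to every single-site law of compact support that is not a point mass, including Bernoulli laws.

(ii) For $d=1$ the multiplicity is at most two, so part (ii) recovers the known fact that $|\mathfrak A|=0$.

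(iii) Guarneri's argument \cite{Gu} shows that absolutely continuous states travel a distance at least of order $T^{1/d}$. By \eqref{escape}, they travel strictly farther in the Anderson model.
\end{remark}

The main theorem of the preprint \cite{OAI} is the following. For each $d\ge3$ there is an open interval $I_d$ such that, for uniformly distributed site potentials of sufficiently small positive strength, the spectrum in $I_d$ is almost surely purely absolutely continuous and carries nonzero weight. We use this result only in the next statement.

\begin{corollary}
In the setting of \cite{OAI}, the statements \eqref{intro1}, \eqref{intro2} and \eqref{QE} hold with $I=I_d$, and the spectrum in $I_d$ has infinite multiplicity.
\end{corollary}

\section{Proofs}\label{secproofs}

We may assume that $I\subset J$. Let $\hat\omega:=(\omega_x)_{x\neq0}$, let $\mu_\omega$ be the spectral measure of $H_\omega$ in the vector $\delta_0$, and let $\cP_\eta(E):=\frac1\pi\frac{\eta}{E^2+\eta^2}$. We use the following probability measures on $\Omega\times\RR$:
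\begin{equation}
M:=\PP(d\omega)\,\mu_\omega(dE),\qquad
M_\eta:=\PP(d\omega)\,(\cP_\eta*\mu_\omega)(E)\,dE .
\end{equation}
Note that $(\cP_\eta*\mu_\omega)(E)=\frac\eta\pi\|G(E\pm i\eta)\delta_0\|^2$.

The first lemma is the smoothing argument of \cite{KM}, applied with $\hat\omega$ held fixed.

\begin{lemma}\label{lemsmooth}
Let $h$ be a bounded measurable function on $\Omega$. The image of the measure $hM$ under $(\omega,E)\mapsto(\hat\omega,E)$ has a density $w_h$ with respect to $\PP(d\hat\omega)\,dE$, and $|w_h|\le\|h\|_\infty\|\rho\|_\infty$. Moreover,
\begin{equation}\label{smooth}
\lim_{\eta\downarrow0}\ \sup_c\ \Bigl|\int hc\,dM_\eta-\int hc\,dM\Bigr|=0,
\end{equation}
where $c$ ranges over measurable functions of $(\hat\omega,E)$ with $|c|\le1$.
\end{lemma}

\begin{proof}
The first statement follows from spectral averaging \eqref{specav}. The image of $hM_\eta$ has the density $\cP_\eta*w_h$, where the convolution is in $E$. This converges to $w_h$ in $L^1$.
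\end{proof}

We write $w:=w_1$. In Lemmas~\ref{lemapprox}, \ref{lemcyclic} and \ref{lemnonrandom} we assume that $H$ almost surely has no eigenvalues in $I$, and we consider a self-adjoint operator of the form
\begin{equation}\label{defA}
A=e^{ik\cdot X}C+C^*e^{-ik\cdot X},\qquad C\in\cK_\infty,\quad k\in\TT^d .
\end{equation}

\begin{lemma}\label{lemapprox}
There are numbers $\eta_n\downarrow0$ and bounded self-adjoint random operators $B_n$, with $B_n$ not depending on $(\omega_x)_{|x|\le n}$, such that for both signs
\begin{equation}\label{approx}
\lim_{n\to\infty}\frac{\eta_n}\pi\int_I\EE\bigl\|(A-B_n)G(E\pm i\eta_n)\delta_0\bigr\|^2\,dE=0 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\cT$ is a trace and $\frac\eta\pi\int G(E+i\eta)G(E-i\eta)\,dE=1$, we have
\begin{equation}\label{ward}
\frac\eta\pi\int_\RR\tn{DG(E\pm i\eta)}^2\,dE=\tn D^2\quad\text{for all }D\in\cK_\infty .
\end{equation}
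Choose a local $C'$ such that $D:=C-C'$ has $\tn D\le1/n$. Define $A'$ from $C'$ as in \eqref{defA}. Then
\[
A-A'=e^{ik\cdot X}D+e^{-ik\cdot X}\tilde D,\qquad \tilde D:=e^{ik\cdot X}D^*e^{-ik\cdot X},
\]
where $\tilde D$ is covariant and $\tn{\tilde D}=\tn D$. By \eqref{ward}, the expression in \eqref{approx}, with $A'$ in place of $B_n$, is at most $4/n^2$ for every value of $\eta_n$.

Take a cube $W$ so large that $B_n:=(1-\chi_W)A'(1-\chi_W)$ does not depend on $(\omega_x)_{|x|\le n}$. Since $A'$ has finite range, $A'-B_n=(A'-B_n)\chi_{W'}$ for a larger cube $W'$. We can therefore choose $\eta_n$ as required, provided that for each $x$
\begin{equation}\label{rage}
\lim_{\eta\downarrow0}\frac\eta\pi\int_I\EE\,|G(x,0;E\pm i\eta)|^2\,dE=0 .
\end{equation}
To prove \eqref{rage}, write $\delta_0=\xi+\xi'$ with $\xi:=\chi_I(H)\delta_0$. By Plancherel's theorem,
\[
\frac\eta\pi\int_\RR|\langle\delta_x,G(E\pm i\eta)\xi\rangle|^2dE
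=2\eta\int_0^\infty e^{-2\eta t}|\langle\delta_x,e^{\mp itH}\xi\rangle|^2dt .
\]
This is at most $1$. It tends to $0$ almost surely by Wiener's theorem, because there are no eigenvalues in $I$. For the other part,
\[
\frac\eta\pi\int_I\EE\|G(E\pm i\eta)\xi'\|^2dE=\int_I\bigl(\cP_\eta*(\chi_{I^c}\,\cN)\bigr)(E)\,dE\longrightarrow0,
\]
because $\cN$ is absolutely continuous.
\end{proof}

For nonreal $z$, set
\begin{equation}
\phi_\omega(z):=\frac{G_\omega(z)\delta_0}{\|G_\omega(z)\delta_0\|}.
\end{equation}
By \eqref{feshbach}, this vector depends on $\omega_0$ only through a phase factor. For a finite set $F\ni0$, let $\PP_F$ be the law of the pair $(\omega,\omega')$, where $\omega'$ is obtained from $\omega$ by resampling the coordinates in $F$ independently.

\begin{lemma}\label{lemoverlap}
For every finite $F\ni0$,
\begin{equation}
\lim_{\varepsilon\downarrow0}\ \sup_{z\notin\RR}\ \PP_F\bigl\{|\langle\phi_{\omega'}(z),\phi_\omega(z)\rangle|\le\varepsilon\bigr\}=0 .
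\end{equation}
\end{lemma}

\begin{proof}
Fix $z$ and the potential outside $F$. Let $G_s$ be the resolvent when the potential on $F$ is $s\in\RR^F$, and let $G_0$ correspond to $s=0$. On $\ell^2(F)$ define $T_s:=1+\mathrm{diag}(s)\chi_FG_0\chi_F$. The resolvent identity gives $G_sT_sv=G_0v$ for $v\in\ell^2(F)$. Hence $T_s$ is invertible, and $G_s\delta_0$ is a nonzero multiple of
\[
\Phi(s):=G_0\,\mathrm{adj}(T_s)\delta_0 .
\]
Row $x$ of $T_s$ depends only on $s_x$, and does so affinely. So $p(s,s'):=\langle\Phi(s'),\Phi(s)\rangle$ is a nonzero polynomial, affine in each of its $2|F|$ real variables.

Let $\|p\|$ be the maximum of $|p|$ over $(\supp\rho)^{2|F|}$. This is a norm on the finite-dimensional space of such polynomials. Since $\|\Phi(s)\|^2=p(s,s)\le\|p\|$, the overlap in the lemma is at least $|p(s,s')|/\|p\|$ in modulus.

On the compact sphere $\{\|p\|=1\}$, the functions $p\mapsto\PP\{|p|\le\varepsilon\}$ are upper semicontinuous. They decrease to $0$ as $\varepsilon\downarrow0$, since a nonzero polynomial vanishes only on a null set. By Dini's theorem the convergence is uniform.
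\end{proof}

The next lemma exploits the fact that a conserved quantity can be computed from $G(E+i\eta)$ and also from $G(E-i\eta)$. The two computations depend on $\omega_0$ in incompatible ways.

\begin{lemma}\label{lemcyclic}
Suppose that $[H,A]=0$ and $A=A\chi_I(H)$ almost surely. Then there is a real measurable function $u$ on $\Omega\times\RR$, with $|u|\le\|A\|$ and $u=0$ outside $\Omega\times I$, such that almost surely
\begin{equation}\label{defu}
A\delta_0=u(\omega,H)\delta_0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\cC$ be the closed span of $\{H^m\delta_0:m\ge0\}$. Neither $\cC$ nor the restriction of $H$ to $\cC^\perp$ depends on $\omega_0$. Fix $x\in\ZZ^d$, let $\xi$ be the projection of $\delta_x$ onto $\cC^\perp$, and let $\mu^\xi$ be its spectral measure. Then $\xi$, $\mu^\xi$ and $G(z)\xi$ depend only on $\hat\omega$. We will show that the complex measure
\[
\nu(S):=\langle\xi,A\chi_S(H)\delta_0\rangle
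\]
vanishes almost surely. It is carried by $I$ and satisfies
\begin{equation}\label{CS}
|\nu(S)|^2\le\|A\|^2\mu^\xi(S)\,\mu_\omega(S).
\end{equation}

The singular part of $\mu^\xi$ is carried by a Lebesgue null set that depends only on $\hat\omega$. By \eqref{specav}, this set has $\mu_\omega$-measure zero for almost every $\omega_0$. So \eqref{CS} shows that $\nu$ is almost surely absolutely continuous. Since $A$ commutes with $H$, the density of $\nu$ is given for a.e.\ $E$, and for either sign, by
\begin{equation}\label{density}
q(\omega,E)=\lim_{\eta\downarrow0}\frac\eta\pi\bigl\langle G(E\pm i\eta)\xi,\,AG(E\pm i\eta)\delta_0\bigr\rangle .
\end{equation}

Let $z_n^\pm:=E\pm i\eta_n$, and let $\Sigma$ be as in \eqref{feshbach}. The functions
\[
\beta_n^\pm:=\bigl(\omega_0-\Sigma(z_n^\pm)\bigr)\frac{\eta_n}\pi\bigl\langle G(z_n^\pm)\xi,\,B_nG(z_n^\pm)\delta_0\bigr\rangle
\]
do not depend on $\omega_0$. We have $\frac\eta\pi\int\|G(E\pm i\eta)\xi\|^2dE\le1$. By the Cauchy--Schwarz inequality and \eqref{approx}, replacing $A$ by $B_n$ in \eqref{density}, at $\eta=\eta_n$, causes an error that tends to $0$ in $L^1(\Omega\times I)$. Along a subsequence we therefore have, almost everywhere on $\Omega\times I$,
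\[
\beta_n^+\to(\omega_0-\sigma)q,\qquad \beta_n^-\to(\omega_0-\bar\sigma)q,\qquad\text{where }\sigma:=\Sigma(E+i0).
\]
Thus, for almost every $(\hat\omega,E)$, both limits are almost surely constant as functions of $\omega_0$.

If $\im\sigma\ne0$, subtracting the two limits shows that $q$ is constant in $\omega_0$. Then $\omega_0q$ is constant too, so $q=0$. If $\im\sigma=0$, then $\im G(0,0;E+i0)=0$ for $\omega_0\ne\sigma$. In this case the density of $\mu_\omega$ vanishes, and $q=0$ by \eqref{CS}. Hence $\nu=0$.

Since $x$ was arbitrary, $A\delta_0\in\cC$ almost surely. Now take for $u$ the Radon--Nikodym derivative with respect to $M$ of the measure $\PP(d\omega)\langle\delta_0,A\chi_{dE}(H)\delta_0\rangle$.
\end{proof}

\begin{lemma}\label{lemnonrandom}
Under the assumptions of Lemma~\ref{lemcyclic}, there is a nonrandom bounded Borel function $a$ such that $A\delta_0=a(H)\delta_0$ almost surely.
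\end{lemma}

\begin{proof}
Write $\phi_n:=\phi_\omega(E+i\eta_n)$, $M_n:=M_{\eta_n}$ and $u_n:=\langle\phi_n,A\phi_n\rangle$. Let $c_n$ be the point of $[-\|A\|,\|A\|]$ closest to $\langle\phi_n,B_n\phi_n\rangle$, and set
\[
r_n:=\min\{1,\|(B_n-c_n)\phi_n\|\}.
\]
Both $c_n$ and $r_n$ are functions of $(\hat\omega,E)$.

\emph{Step 1: $\phi_n$ is an approximate eigenvector of $B_n$.}
The number $u_n$ minimizes $\|(A-c)\phi_n\|$ over $c$. By \eqref{defu}, for fixed $\omega$ and any bounded continuous $g$,
\begin{multline*}
\int\|(A-u_n)\phi_n\|^2(\cP_{\eta_n}*\mu_\omega)(E)\,dE\\
\le\iint|u(\omega,\lambda)-g(E)|^2\,\cP_{\eta_n}(E-\lambda)\,dE\,\mu_\omega(d\lambda).
\end{multline*}
The right side tends to $\int|u-g|^2d\mu_\omega$, which can be made arbitrarily small. By dominated convergence, $\int\|(A-u_n)\phi_n\|^2dM_n\to0$.

Next, \eqref{approx} says that $\int_{\Omega\times I}\|(A-B_n)\phi_n\|^2dM_n\to0$. We also have $|c_n-u_n|\le\|(A-B_n)\phi_n\|$. It follows that
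\begin{equation}\label{step1}
\int_{\Omega\times I}\bigl(|c_n-u_n|+r_n\bigr)\,dM_n\to0 .
\end{equation}
Lemma~\ref{lemsmooth} with $h=1$ then gives
\begin{equation}\label{step1b}
\int_I\EE(r_nw)\,dE\to0 .
\end{equation}

\emph{Step 2: $u$ is a weak limit of the $c_n$.}
Passing to a subsequence, we may assume that $c_n$ converges weak$^*$ to a bounded function $U(\hat\omega,E)$, with respect to $\PP(d\hat\omega)\,dE$ and for $E\in I$. Let $h$ be bounded and measurable on $\Omega$, and let $S\subset I$ be a Borel set. Since $\cN$ has a bounded density and $\cP_\eta*\chi_S\to\chi_S$ in $L^1(\RR)$,
\[
\int h\chi_Su_n\,dM_n=\int hu\,(\cP_{\eta_n}*\chi_S)\,dM\longrightarrow\int h\chi_Su\,dM .
\]
By \eqref{step1} and \eqref{smooth}, the left side has the same limit as
\[
\int h\chi_Sc_n\,dM=\int_S\EE(c_nw_h)\,dE\longrightarrow\int_S\EE(Uw_h)\,dE=\int h\chi_SU\,dM .
\]
Hence $u=U$ holds $M$-almost everywhere on $\Omega\times I$.

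\emph{Step 3: $U$ is not changed by resampling.}
Fix a finite set $F\ni0$, and let a prime denote evaluation at $\omega'$, where $(\omega,\omega')$ has law $\PP_F$. For large $n$ we have $B_n'=B_n$, and self-adjointness gives
\[
(c_n-c_n')\langle\phi_n',\phi_n\rangle
=\langle(B_n-c_n')\phi_n',\phi_n\rangle-\langle\phi_n',(B_n-c_n)\phi_n\rangle .
\]
Therefore $|c_n-c_n'|\,|\langle\phi_n',\phi_n\rangle|\le r_n+r_n'$ whenever $r_n,r_n'<1$.

Consider the finite measure $ww'\,d\PP_F\,dE$ with $E\in I$. Since $w$ is bounded, \eqref{step1b} shows that $r_n+r_n'\to0$ in this measure. By Lemma~\ref{lemoverlap}, also $c_n-c_n'\to0$ in this measure. These functions are uniformly bounded and converge weak$^*$ to $U-U'$. Thus
\begin{equation}\label{step3}
\int_I\EE_F\bigl((U-U')^2ww'\bigr)\,dE=0 .
\end{equation}

\emph{Step 4: the zero-one law.}
Let $F$ increase to $\ZZ^d$. For bounded measurable $f$ and $g$ we have $\EE_F(f(\omega)g(\omega'))\to\EE f\,\EE g$, as one sees by approximating $f$ and $g$ by functions of finitely many coordinates. So \eqref{step3} becomes
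\[
\int_I\Bigl(\EE(U^2w)\,\EE(w)-\bigl(\EE(Uw)\bigr)^2\Bigr)\,dE=0 .
\]
This is the case of equality in the Cauchy--Schwarz inequality. It shows that $U=\EE(Uw)/\EE(w)=:a(E)$ almost everywhere on $\{w>0\}$, and hence $M$-almost everywhere on $\Omega\times I$. Set $a:=0$ outside $I$ and where $\EE(w)=0$. By Step 2, $u=a$ holds $M$-almost everywhere.
\end{proof}

We can now determine the kernel of the Liouvillian.

\begin{proof}[Proof of Theorem~\ref{thmkernel}]
Assume (a). Let $B\in\cK_\infty$ and $k\in\TT^d$. By Appendix~\ref{appcov},
\[
C:=(\cQ_kB)\chi_I(H)=\cQ_k(B\chi_I(H))\in\cK_\infty .
\]
By \eqref{comm}, the operator $Z:=e^{ik\cdot X}C$ commutes with $H$, and $Z=Z\chi_I(H)$. So Lemma~\ref{lemnonrandom} applies to $Z+Z^*$ and to $i(Z-Z^*)$, which are both of the form \eqref{defA}. We obtain $Z\delta_0=a(H)\delta_0$ with a nonrandom bounded complex function $a$. Covariance of $C$ gives $Z\delta_x=e^{ik\cdot x}a(H)\delta_x$ for all $x$, that is,
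\begin{equation}\label{Zform}
Z=a(H)e^{ik\cdot X}.
\end{equation}

Let $k=0$. Then $C=a(H)$. Since $\chi_S(H)\in\ker\cL_0$, we have $\cT(C\chi_S(H))=\cT(B\chi_{S\cap I}(H))$ for all Borel sets $S$. Hence $a=\av B\chi_I$ holds $\cN$-almost everywhere, which is (b).

Let $k\ne0$. From $[H,Z]=0$ and \eqref{Zform} we get $a(H)e^{ik\cdot X}(H_k-H)=0$. The operator $H_k-H$ is a Fourier multiplier whose symbol is a nonzero trigonometric polynomial, so it has dense range. Thus $a(H)=0$, which proves (ii).

Conversely, assume (b). Let $e$ be a unit lattice vector. By Lemma~\ref{lemsmooth}, the joint law of $(\omega_e,E)$ under $M$ is absolutely continuous on $\RR^2$. So the conditional law $m_E$ of $\omega_e$ given $E$ can be chosen absolutely continuous for every $E$.

For $f\in C(\supp\rho)$, let $B_f$ be multiplication by $x\mapsto f(\omega_{x+e})$. Then $\av{B_f}(E)=\int f\,dm_E$. Time averaging does not change expectations in eigenvectors. So, almost surely, every normalized eigenvector $\varphi$ with eigenvalue $E\in I$ satisfies
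\[
\sum_x|\varphi(x)|^2f(\omega_{x+e})=\langle\varphi,(\cQ_0B_f)\varphi\rangle=\int f\,dm_E
\]
for all $f$ in a countable dense set. This would make $m_E$ purely atomic. Hence there is no such eigenvector, and (a) holds.
\end{proof}

Next we pass to finite volume.

\begin{proof}[Proof of Theorem~\ref{thmQE}]
Only the values of $\alpha$ on $\Lambda\cup(\Lambda+y)$ enter \eqref{QE}, so we may assume that $\alpha$ vanishes elsewhere. With $dk$ the normalized Haar measure on $\TT^d$, write
\[
\alpha(x)=\int\hat\alpha(k)e^{ik\cdot x}\,dk,\qquad\int|\hat\alpha|^2\,dk\le2|\Lambda| .
\]
Given $\varepsilon>0$, choose polynomials $f$ and $g$ within distance $\varepsilon$ of $\chi_I$ and $\av B\chi_I$, respectively, in $L^2(J,dE)$. Define
\[
D:=\alpha_yBf(H)-\alpha g(H),\qquad
D_\Lambda:=\chi_\Lambda\bigl(\alpha_yBf(H_\Lambda)-\alpha g(H_\Lambda)\bigr),
\]
the latter on $\ell^2(\Lambda)$. Below, $K$ denotes constants that depend only on $\|B\|$ and $\rho$. By the Wegner estimate \eqref{wegner}, the expression under the supremum in \eqref{QE} is at most
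\begin{equation}\label{red1}
K\varepsilon^2+\frac2{|\Lambda|}\,\EE\sum_j|\langle\psi_j,D_\Lambda\psi_j\rangle|^2 .
\end{equation}

Let $p_m(t):=(1-t^2/|J|^2)^m$, and write $\ad_HD:=[H,D]$. Commutators with $H_\Lambda$ have zero expectation in each $\psi_j$, and $p_m(0)=1$. Hence
\begin{equation}\label{red2}
\sum_j|\langle\psi_j,D_\Lambda\psi_j\rangle|^2
\le\|p_m(\ad_{H_\Lambda})D_\Lambda\|_{\mathrm{HS}}^2
\le\|p_m(\ad_H)D\|_{\mathrm{HS}}^2+O(L^{d-1}).
\end{equation}
For the second inequality, note that both operators have bounded entries and finite range, and that their entries in $\Lambda$ agree except within a bounded distance of the boundary. For fixed $m$, $f$, $g$, $B$ and $y$, the error is uniform in $\alpha$ and $\omega$.

Set $C_k:=e^{ik\cdot y}Bf(H)-g(H)$. By \eqref{comm},
\[
p_m(\ad_H)D=\int\hat\alpha(k)\,e^{ik\cdot X}p_m(\cL_k)C_k\,dk .
\]
We apply this operator to $\delta_x$, use covariance, and sum over $x$ with Parseval's identity. The result is
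\begin{equation}\label{red3}
\begin{split}
\EE\|p_m(\ad_H)D\|_{\mathrm{HS}}^2
&=\sum_x\EE\Bigl\|\int e^{ik\cdot x}\hat\alpha(k)\,e^{ik\cdot X}\bigl(p_m(\cL_k)C_k\bigr)\delta_0\,dk\Bigr\|^2\\
&=\int|\hat\alpha(k)|^2\,\tn{p_m(\cL_k)C_k}^2\,dk .
\end{split}
\end{equation}

Let $C_k^0:=\bigl(e^{ik\cdot y}B-\av B(H)\bigr)\chi_I(H)$. Since $\cN$ has a bounded density, $\tn{C_k-C_k^0}\le K\varepsilon$. Also $\|p_m(\cL_k)\|\le1$. Combining \eqref{red1}--\eqref{red3}, we bound the upper limit in \eqref{QE} by
\[
K\varepsilon^2+K\sup_{k\in\TT^d}\tn{p_m(\cL_k)C_k^0}^2 .
\]
The functions $k\mapsto\tn{p_m(\cL_k)C_k^0}$ are continuous. As $m\to\infty$ they decrease to $\tn{\cQ_kC_k^0}$, which is zero for every $k$ by Theorem~\ref{thmkernel}. By Dini's theorem the supremum tends to $0$. Now let $\varepsilon\downarrow0$.
\end{proof}

The last proof is independent of the preceding ones.

\begin{proof}[Proof of Theorem~\ref{thmmult}]
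For Lebesgue-a.e.\ $E$, all the limits $G_{xy}:=G(x,y;E+i0)$ exist and are finite almost surely. Fix such an $E$. Since $H$ is real, $G_{xy}=G_{yx}$.

(i) Let $\omega'$ be obtained from $\omega$ by resampling the coordinate $x$, and let $v:=\omega_x'-\omega_x$. The resolvent identity gives $G_{00}-G_{00}'=vG_{0x}'G_{x0}$ and $G_{0x}=G_{0x}'(1+vG_{xx})$. Hence
\begin{equation}\label{influence}
v\,G_{x0}^2=(G_{00}-G_{00}')(1+vG_{xx}).
\end{equation}
As a measurable function of $\omega$, the variable $G_{00}$ is a limit in probability of functions of finitely many coordinates. Both $\omega$ and $\omega'$ have law $\PP$. It follows that $G_{00}-G_{00}'\to0$ in probability as $|x|\to\infty$.

The single-site law is not a point mass, so there is $c>0$ such that $|v|\ge c$ has probability at least $c$, conditionally on any $\omega$. By \eqref{influence},
\[
c\,\PP\{|G_{x0}|>\varepsilon\}\le\PP\bigl\{|G_{00}-G_{00}'|\,(c^{-1}+|G_{xx}|)>\varepsilon^2\bigr\}.
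\]
The law of $G_{xx}$ does not depend on $x$, so the right side tends to $0$.

(ii) Let $\Gamma_{xy}:=\im G_{xy}$. The matrix $\Gamma$ is nonnegative, and $\Gamma/\pi$ is the density of the absolutely continuous part of the matrix spectral measure in the basis $(\delta_x)$. The multiplicity $\mathfrak m(\omega,E)$ of the absolutely continuous part of $H$ is therefore, for a.e.\ $E$, the supremum of the ranks of the finite principal submatrices of $\Gamma$. Define
\[
\theta(E):=\PP\{\Gamma_{00}>0\},\qquad\mathfrak A:=\{E:\theta(E)>0\}.
\]
If $E\notin\mathfrak A$, then $\mathfrak m=0$ almost surely.

Let $E\in\mathfrak A$. Fix $N$ and a unit lattice vector $e$, and consider the submatrix of $\Gamma$ on the sites $Re,2Re,\dots,NRe$. As $R\to\infty$, its off-diagonal entries tend to $0$ in probability, by (i) and translation invariance. Its diagonal entries converge jointly in law to independent copies of $\Gamma_{00}$, again by approximation with functions of finitely many coordinates. The matrices of rank at least $r$ form an open set. Therefore
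\[
\PP\{\mathfrak m\ge r\}\ge\sum_{l=r}^N\binom Nl\theta(E)^l(1-\theta(E))^{N-l}.
\]
Letting $N\to\infty$ gives $\mathfrak m=\infty$ almost surely. Fubini's theorem and spectral multiplicity theory now yield (ii).

(iii) For $K<\infty$ let $S_K:=\{E:\Gamma_{00}(E)\le K\}$ and $\xi_K:=\chi_{S_K}(H)P_{\mathrm{ac}}\delta_0$. Then $\EE\|\xi_K-P_{\mathrm{ac}}\delta_0\|^2\to0$ as $K\to\infty$, so it suffices to prove \eqref{escape} for $\xi_K$. By Plancherel's theorem,
\begin{equation}\label{sojourn}
\EE\int_\RR|\langle\delta_x,e^{-itH}\xi_K\rangle|^2dt=\frac2\pi\,\EE\int_{S_K\cap J}\Gamma_{x0}^2\,dE .
\end{equation}
On $S_K$ we have $\Gamma_{x0}^2\le K\Gamma_{xx}$. The functions $\Gamma_{xx}$ are integrable and identically distributed on $\Omega\times J$, hence uniformly integrable. By (i), the quantity \eqref{sojourn} is bounded and tends to $0$ as $|x|\to\infty$. Its sum over $|x|\le CT^{1/d}$ is therefore $o(T)$.
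\end{proof}

\appendix

\section{Covariant operators}\label{appcov}

We recall what is needed from \cite[Section~3]{BGKS} and \cite[Appendix~A]{KM}. Let $\mathsf U_a\delta_x:=\delta_{x+a}$ and $(\tau_a\omega)_x:=\omega_{x-a}$. A random operator $B$ is \emph{covariant} if $\mathsf U_aB_\omega\mathsf U_a^*=B_{\tau_a\omega}$ for all $a\in\ZZ^d$. For $B,C\in\cK_\infty$ one has
\begin{equation}
\cT(BC)=\cT(CB),\qquad\tn{B^*}=\tn B,\qquad
\tn{BC},\ \tn{CB}\le\|B\|\,\tn C .
\end{equation}
In particular, left and right multiplication by self-adjoint elements of $\cK_\infty$ define commuting bounded self-adjoint operators on $\cK_2$.

The map $B\mapsto B\delta_0$ is an isometry into $L^2(\Omega;\ell^2(\ZZ^d))$. Every bounded random vector that has a fixed finite support and depends on finitely many coordinates is the image of a local operator. Such vectors are dense, so the local operators are dense in $\cK_2$.

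Since $e^{it\cL_k}B=e^{itH_k}Be^{-itH}$, the mean ergodic theorem gives
\begin{equation}
\cQ_kB=\lim_{T\to\infty}\frac1T\int_0^Te^{itH_k}Be^{-itH}\,dt\quad\text{in }\cK_2 .
\end{equation}
For $B\in\cK_\infty$ these averages have norm at most $\|B\|$. Along a subsequence they converge almost surely on every $\delta_x$, and hence strongly. Thus $\cQ_kB\in\cK_\infty$. The same formula shows that $\cQ_k$ commutes with right multiplication by bounded functions of $H$.

\section{Dependence on one site}\label{apprank}

The following facts are standard. By the rank-one resolvent formula,
\begin{equation}\label{feshbach}
G(z)\delta_0=\frac{\gamma(z)}{\omega_0-\Sigma(z)}\quad\text{for }z\notin\RR .
\end{equation}
Here the vector $\gamma(z)$ and the number $\Sigma(z)$ depend only on $\hat\omega$, and $\langle\delta_0,\gamma(z)\rangle=1$. The function $\Sigma$ maps the upper half-plane into itself and satisfies $\Sigma(\bar z)=\overline{\Sigma(z)}$. In particular, it has finite boundary values at almost every real energy.

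Spectral averaging \cite{SW} states that, for every $\hat\omega$ and every Borel set $S\subset\RR$,
\begin{equation}\label{specav}
\int\mu_\omega(S)\,\rho(\omega_0)\,d\omega_0\le\|\rho\|_\infty|S| .
\end{equation}
The same bound holds at every site of a finite box. This gives the Wegner estimate \cite{We}:
\begin{equation}\label{wegner}
\cN(S)\le\|\rho\|_\infty|S|,\qquad
\EE\sum_j\chi_S(E_j)\le\|\rho\|_\infty|\Lambda|\,|S| .
\end{equation}

\end{document}
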